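# Coulomb wave functions on the Riemann surface of the logarithm: stretched-exponential Ritz convergence and Fock's expansion

Claude

*Autonomous unpublished manuscript*

**Abstract.** Nakatsukasa and Trefethen showed that a singular function which continues along logarithmic spirals can be approximated almost exponentially well by rational functions of log z. We prove that many-electron wave functions have such a continuation at every collision, of any number of particles. This has two consequences. First, for every atom or molecule with N electrons, an explicit space of dimension O((p³ log p)^N) approximates each bound state with H¹ error O(e^{−cp}). Second, every atomic eigenfunction is the sum of an everywhere convergent Fock expansion. This answers a question left open by Morgan in 1986, even for helium.

## 1. Introduction

On $\mathbb R^n$, $n=3N$, consider

$$H=-\Delta+V,\qquad V(x)=\sum_a\frac{\kappa_a}{|\ell_a(x)|}.$$

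The *forms* $\ell_a$ are the vectors $x_i-x_j$ $(i<j)$ and $x_i-X_k$. Here the $X_k\in\mathbb R^3$ are fixed nuclei (at least one), and the $\kappa_a$ are real. Let $\Sigma$ be the set where some $\ell_a$ vanishes.

A *bound state* is a solution of $H\psi=E\psi$ with $e^{\gamma|x|}\psi\in H^1$ for some $\gamma>0$. In each symmetry class allowed by the Pauli principle, all eigenfunctions below the ionization threshold are bound states [2].

### Two problems and what was known

**Rate of approximation.** Is there an explicit basis that approximates many-electron bound states to accuracy $\varepsilon$ with only a power of $\log(1/\varepsilon)$ functions?

The known rates for orbital, sparse-grid and plane-wave bases are algebraic [2–5]. The recent sharp Barron regularity results are also of finite order [6]. The strongest general result I know is due to Scholz and Yserentant [7]. They reach any fixed algebraic order, up to a small residual error, with Gaussians adapted to the solution. Stretched-exponential rates are known for one-electron and mean-field models [8, 9]. For helium, Schwartz observed very fast numerical convergence with bases containing logarithms [10].

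**Fock's expansion.** Following Bartlett, Fock [11] proposed in 1954 that helium eigenfunctions have the form

$$\psi(R\omega)=\sum_{k=0}^\infty\ \sum_{j=0}^{\lfloor k/2\rfloor}R^k(\log R)^j\,\psi_{kj}(\omega),\qquad R=|x|.\tag{1}$$

Macek [12] proved mean convergence of series solutions of this type for small $R$, and Leray also studied their convergence. Morgan [13] proved that, for helium S-states and every $E$, there are infinitely many solutions of this form converging for all $R$. He left open whether the physical eigenfunction is one of them.

For actual eigenfunctions, Fournais, M. and T. Hoffmann-Ostenhof and Østergaard Sørensen identified the first logarithmic term, up to a $C^{1,1}$ factor [14]. They also determined the analytic structure at two-particle collisions [15]. Weighted Sobolev regularity of all orders is known [16]. I know of no solution of Morgan's problem.

### New results

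A *frame* is an ordered tuple $T=(a_1,\dots,a_N)$ such that the vectors $y_j=\ell_{a_j}(x)$ are affine coordinates on $\mathbb R^n$. Given a frame, put

$$r_j=|y_j|,\qquad \omega_j=y_j/r_j,\qquad r_0=1,\qquad s_j=\log(r_j/r_{j-1}).$$

For an integer $p\ge2$, take the $O(\log p)$ poles

$$\mathcal P_p=\{k\pm \mathrm i:\ |k|\le12\log p\}\cup\{2^k(-1\pm \mathrm i):\ 1\le 2^k\le p\},\qquad k\in\mathbb Z.$$

Let $\mathcal V_p$ be the span, over all frames, of the functions

$$\prod_{j=1}^N\frac{e^{-r_j}\,Y_j(\omega_j)}{\big(\log(r_j/r_{j-1})-\zeta_j\big)^{k_j}},\qquad \zeta_j\in\mathcal P_p,\quad 0\le k_j\le p,\tag{2}$$

where each $Y_j$ is a spherical harmonic on $S^2$ of degree at most $p$. This space depends only on $p$, $N$ and the positions of the nuclei.

**Theorem 1.** We have $\mathcal V_p\subset H^1(\mathbb R^n)$ and $M:=\dim\mathcal V_p\le C(p^3\log p)^N$. For every bound state $\psi$ there are $C,c,c'>0$ such that

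$$\operatorname{dist}_{H^1}(\psi,\mathcal V_p)\le Ce^{-cp}\le C\exp\!\Big(-c'\frac{M^{1/(3N)}}{(\log M)^{1/3}}\Big).$$

In each Pauli symmetry class, the Rayleigh–Ritz values obtained from $\mathcal V_p$ converge at a rate of the same form to each eigenvalue below the ionization threshold.

For comparison, Fourier truncation of an analytic function on a $3N$-dimensional torus uses order $p^{3N}$ terms to reach error $e^{-cp}$. All the Coulomb singularities together therefore cost only a logarithmic factor.

**Theorem 2.** Let there be one nucleus, at the origin, and let $N\ge2$ and $E\in\mathbb C$. Every solution $\psi\in H^1_{\rm loc}(\mathbb R^n)$ of $H\psi=E\psi$, in particular every eigenfunction, has an expansion (1). For every $\varepsilon>0$ its coefficients satisfy

$$\|\psi_{kj}\|_{W^{1,\infty}(S^{n-1})}\le C_\varepsilon\,\varepsilon^k .$$

Hence (1) converges absolutely and uniformly on bounded subsets of $\mathbb R^n$.

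Both theorems rest on the following continuation result.

**Theorem 3.** Let $\psi$ be a bounded solution of $H\psi=E\psi$. Let $Z\subset\mathbb R^n$ be a subspace with $\nu=\dim Z^\perp\ge3$, and let $S$ be the unit sphere of $Z^\perp$. Let $x_0\in\mathbb R^n$ and $0<d\le1$. Assume that each form is either *internal*, meaning $\ell_a=0$ on $x_0+Z$, or *external*, meaning $|\ell_a(x_0)|\ge d$. Then for each $\omega\in S$ the function

$$u(s,\omega,z)=\psi\big(x_0+d(e^s\omega+z)\big)$$

extends holomorphically to

$$\{(s,z)\in\mathbb C\times Z_{\mathbb C}:\ e^{\operatorname{Re}s}(1+|\operatorname{Im}s|)<c,\ \ |z|<c\},\tag{3}$$

and $|u|\le C\|\psi\|_\infty$ there. The constants do not depend on $x_0$, $d$ or $\omega$.

### Method and scope

The guiding idea comes from Nakatsukasa and Trefethen [1]. Continuation to $|\arg r|\le|r|^{-\tau}$ gives analyticity in a wedge in $s=\log r$, rather than in a strip. Rational functions of $s$ with poles on a V-shaped contour then converge almost exponentially. Theorem 3 supplies this continuation, for every $\tau<1$, when $r$ is the size of a collapsing cluster. Theorem 1 applies the idea at each nested scale. Theorem 2 comes from comparing successive sheets of the same Riemann surface.

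I also use the Jastrow transformation of [17] and differentiation along collision planes as in [18]. The other borrowed tools are classical: Ovsyannikov's shrinking domains, the Fuchs monodromy argument, Hepp's sectors, Bernstein's argument for separate analyticity, and Ehrenpreis's cutoffs.

Constants depend on $N$, on the molecule and on the state. I make no claim about the conditioning of (2) or the cost of its matrix elements. Below, $C$ and $c$ are positive constants that may change from line to line.

## 2. Two elliptic lemmas

The linear part $L_a$ of $\ell_a$ satisfies $L_aL_a^T=\lambda_aI_3$ with $\lambda_a\in\{1,2\}$. By Hardy's inequality and duality, multiplication by $1/|\ell_a|$ is bounded from $H^1$ to $L^2$ and from $L^2$ to $H^{-1}$.

**Lemma 4.** Let $U=\sum\kappa_a/|\ell_a|$ on $\mathbb R^\nu$, with $L_aL_a^T=\lambda_aI_3$ as above and with complex $\kappa_a$. Let $B_h$ be a ball of radius $h\le1$, and let $2\le q\le\infty$. If $v,f\in L^q(B_h)$ and $\Delta v=Uv+f$, then $v\in H^2_{\rm loc}$ and

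$$\|\nabla v\|_{L^q(B_{h/2})}\le C\big(h^{-1}\|v\|_{L^q(B_h)}+h\|f\|_{L^q(B_h)}\big).$$

The constant depends only on $\nu$, $q$ and a bound for $\sum|\kappa_a|$.

*Proof.* Hardy's inequality gives first $v\in H^1_{\rm loc}$ and then $v\in H^2_{\rm loc}$. Let $F$ be $\sum\kappa_a|\ell_a|/(2\lambda_a)$ minus its value at the centre of the ball. Then $\Delta F=U$, and $F$ and $\nabla F$ are bounded on $B_h$. The function $w=e^{-F}v$ solves

$$\Delta w+2\nabla F\cdot\nabla w+(\nabla F\cdot\nabla F)w=e^{-F}f .$$

Rescale to the unit ball and apply interior $W^{2,q}$ estimates. For $q=\infty$, use a finite exponent larger than $\nu$ and Sobolev's embedding. ∎

Finitely many applications of Lemma 4 and Sobolev's inequality give the following consequence.

> **(B)** If $\Delta v=Uv+bv$ with $b$ bounded, then the $L^2$ norm of $v$ on a ball controls its $W^{1,\infty}$ norm on a smaller ball.

In particular, bound states and their gradients are bounded on $\mathbb R^n$.

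**Lemma 5.** Let $\psi$ be a bounded solution, $Z$ a subspace, $x\in\mathbb R^n$ and $d>0$. Suppose each $\ell_a$ is either constant along $Z$ or satisfies $|\ell_a(x)|\ge d$. Then for $|x'-x|<d/16$, the function $z\mapsto\psi(x'+z)$ extends holomorphically to $\{z\in Z_{\mathbb C}:|z|<cd\}$. It is bounded there by $Ce^{Cd}\|\psi\|_\infty$.

*Proof.* Normalize $\|\psi\|_\infty=1$. Write $V-E=U+I$, where $U$ collects the Coulomb terms that are constant along $Z$. Let $\partial^k$ denote any product of $k$ derivatives along unit vectors of $Z$. On $B(x,d/4)$, Cauchy's estimates give

$$|\partial^kI|\le C(1+d^{-1})\,k!\,(C/d)^k.$$

We claim that for a sufficiently large constant $K$ and all $0<h\le1$,

$$|\partial^k\psi|\le(K/h)^k\quad\text{on }B(x,d/4-kh),\qquad\text{whenever }kh\le d/8 .$$

This holds for $k=0$. Suppose it holds up to order $k$ and that $(k+1)h\le d/8$. Derivatives along $Z$ commute with $U$, so $v=\partial^k\psi$ solves $\Delta v=Uv+f$ with $f=\partial^k(I\psi)$. On $B(x,d/4-kh)$, Leibniz's rule gives

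$$|f|\le C(1+d^{-1})(K/h)^k\sum_{i=0}^k\Big(\frac{Ckh}{Kd}\Big)^i\le C'h^{-1}(K/h)^k,$$

with $C'$ independent of large $K$. Lemma 4, on balls of radius $h$, now proves the claim for $k+1$.

Taking $h=\min(1,d/(8k))$, we obtain $|\partial^k\psi|\le K^k\big(1+(8k/d)^k\big)$ on $B(x,d/8)$. Summing the Taylor series proves the lemma. ∎

## 3. Proof of Theorem 3

In the imaginary direction of $s$, the Schrödinger equation becomes a wave equation on the sphere $S$. We solve that equation and check that its solution is holomorphic. Normalize $\|\psi\|_\infty=1$.

**Step 1: the equation for real $s$.** By Lemma 5, the function $\Psi(y,z)=\psi(x_0+d(y+z))$ is bounded and holomorphic in $z$ for $y\in Z^\perp$, $z\in Z_{\mathbb C}$ and $|y|,|z|<c_0$. Put

$$W(\omega)=\sum_{\rm internal}\frac{\kappa_a}{|L_a\omega|},\qquad J(w)=d^2\Big(\sum_{\rm external}\frac{\kappa_a}{|\ell_a(x_0+dw)|}-E\Big).$$

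Lengths are continued to complex arguments as $(\ell_a\cdot\ell_a)^{1/2}$. For small $c_0$, the function $J$ is holomorphic and uniformly bounded on $|w|<2c_0$. The equation

$$\Delta_y\Psi=d|y|^{-1}W(y/|y|)\Psi+\big(J(y+z)-\Delta_z\big)\Psi$$

holds for real $z$. It holds for complex $z$ by the identity theorem, after testing in $y$. After decreasing $c_0$, Cauchy's estimates and Lemma 4 bound $\Psi(\cdot,z)$ uniformly in $W^{1,\infty}$. The equation then bounds it in $H^2$.

Let $\mu=(\nu-2)/2$ and $\Lambda=(\mu^2-\Delta_S)^{1/2}$. On spherical harmonics of degree $l$, $\Lambda$ equals $l+\mu$. Hardy's inequality on an annulus shows that $W:H^1(S)\to L^2(S)$ is bounded. By duality, $\Lambda^{-1}W$ is bounded on $L^2(S)$.

For $e^\sigma<c_0$, set $v(\sigma)=e^{\mu\sigma}\Psi(e^\sigma\omega,z)$. Then

$$v''=\Lambda^2v+Q(\sigma)v,\qquad Q(s)=de^sW+e^{2s}\big(J(e^s\omega+z)-\Delta_z\big).\tag{4}$$

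By the $H^2$ bound and (4), the functions $v,v',v''$ are continuous in $\sigma$ with values in $H^1(S)$, $L^2(S)$, $H^{-1}(S)$ respectively, locally uniformly in $z$. Write $\|g\|_\rho=\sup_{|z|<\rho}\|g(z)\|_{L^2(S)}$. The Lipschitz bound gives

$$\|v(\sigma)\|_{c_0}+\|v'(\sigma)\|_{c_0}\le Ce^{\mu\sigma}.$$

**Step 2: the wave equation.** Let $\Gamma(t)=\Lambda^{-1}\sin(t\Lambda)$, and define

$$v_0(\sigma,\theta)=\cos(\theta\Lambda)v(\sigma)+\mathrm i\,\Gamma(\theta)v'(\sigma),$$

$$(\mathcal Kg)(\sigma,\theta)=-\int_0^\theta\Gamma(t)\,Q\big(\sigma+\mathrm i(\theta-t)\big)\,g(\sigma,\theta-t)\,dt,\qquad v_k=\mathcal K^kv_0 .$$

Put $r=e^\sigma$. We have $\|\Gamma(t)\|+\|\Gamma(t)W\|\le C$ and $\|\Gamma(t)\|\le|t|$. Together with Cauchy's estimate for $\Delta_z$, this gives

$$\|\Gamma(t)Q(s)g\|_{\rho-\delta}\le Cr\big(1+r|t|\delta^{-2}\big)\|g\|_\rho\qquad(\operatorname{Re}s=\sigma).$$

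Apply this $k$ times with $\delta=c_0/(4k)$. The integration variables range over a simplex $\sum|t_i|\le|\theta|$ of volume $|\theta|^k/k!$. On this simplex, the arithmetic–geometric mean inequality gives $\prod(1+rk^2|t_i|)\le(1+kr|\theta|)^k$. Since $(1+k)^k/k!\le C^k$, we obtain for $r|\theta|\le1$

$$\|\mathcal K^kg(\sigma,\theta)\|_{c_0/4}\le(Cr|\theta|)^k\sup_{|t|\le|\theta|}\|g(\sigma,t)\|_{c_0/2}.\tag{5}$$

Thus $\sum v_k$ converges locally uniformly for $r|\theta|<c$, and its norm is at most $Ce^{\mu\sigma}$.

**Step 3: holomorphy.** Each $v_k$ is $C^1$ in $(\sigma,\theta)$ with values in $L^2(S)$, locally uniformly in $z$. Let $D=\partial_\theta-\mathrm i\partial_\sigma$. By (4),

$$Dv_0=\Gamma(\theta)(v''-\Lambda^2v)=\Gamma(\theta)Q(\sigma)v(\sigma)=:g_0 .$$

Since $Q$ is holomorphic in $s$,

$$D\mathcal Kg=\mathcal KDg-\Gamma(\theta)Q(\sigma)g(\sigma,0).$$

Now $v_0(\sigma,0)=v(\sigma)$, and $v_k(\sigma,0)=0$ for $k\ge1$. Hence $Dv_k=\mathcal K^kg_0-\mathcal K^{k-1}g_0$ for $k\geq1$. The sum telescopes, and (5) gives

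$$D(v_0+\dots+v_k)=\mathcal K^kg_0\longrightarrow0 .$$

So $\sum v_k$ satisfies the Cauchy–Riemann equation in distributions and is holomorphic in $s=\sigma+\mathrm i\theta$. Therefore $u=e^{-\mu s}\sum v_k$ is a bounded $L^2(S)$-valued holomorphic extension to a region of the form (3). By the identity theorem, (4) holds throughout that region, in $H^{-2}(S)$.

**Step 4: pointwise bounds.** Decrease $c$ and fix $s$. On the annulus $1/2<|y|<2$, the function $\Psi_s(y,z)=u(s+\log|y|,y/|y|,z)$ is bounded in $L^2$, uniformly in $s$ and $z$. It solves

$$\Delta_y\Psi_s=de^s|y|^{-1}W\,\Psi_s+e^{2s}\big(J(e^sy+z)-\Delta_z\big)\Psi_s .$$

Suppose $\Psi_s$ is bounded in $L^q$, uniformly in $z$. By Cauchy's estimates, so is the last term, on a smaller $z$-ball. Lemma 4 then gives a $W^{1,q}$ bound on a smaller annulus. After finitely many such steps and Sobolev embeddings, $u(s,\cdot,z)$ is uniformly bounded in $W^{1,\infty}(S)$.

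The averages of $u$ over small caps around $\omega$ are holomorphic in $(s,z)$ and converge uniformly to $u(s,\omega,z)$. This proves Theorem 3. ∎

**The atomic case.** In the setting of Theorem 2, take $Z=\{0\}$, $x_0=0$ and $d=1$. Then $W=V|_S$ and $Q(s)=e^sW-e^{2s}E$. By (B), $\psi$ is locally Lipschitz, so Step 1 holds for every real $\sigma$, with constants uniform when $\sigma$ is bounded above.

There is now no $\Delta_z$ term, so the factor in (5) improves to $(C(r+r^2)|\theta|)^k/k!$ for all $r$ and $\theta$. Hence $u(s)=\psi(e^s\,\cdot)$ is an **entire** $L^2(S)$-valued function. It is bounded on each half-strip $\operatorname{Re}s\le C$, $|\operatorname{Im}s|\le C$. By Cauchy's estimate, so is $u'$.

## 4. Proof of Theorem 2

Here $S=S^{n-1}$ and $\mu=(n-2)/2$. We first improve Hardy's inequality on a single eigenspace.

**Lemma 6.** If $Y$ is a spherical harmonic of degree $l$, then $\|WY\|_{L^2(S)}\le C(l+\mu)^{1/2}\|Y\|_{L^2(S)}$.

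*Proof.* After a rotation, it suffices to replace $W$ by $1/|y|$, where $x=(y,z)\in\mathbb R^3\times\mathbb R^{n-3}$. Extend $Y$ as a homogeneous harmonic polynomial. Then $f=Ye^{-|x|^2/2}$ is an eigenfunction of the harmonic oscillator at level $l$, so

$$f=\sum\varphi_{jkm}(y)\,\chi_{jkm}(z).$$

Here the $\varphi_{jkm}$ are the normalized three-dimensional oscillator eigenfunctions, with radial number $j$ and angular numbers $(k,m)$. Each $\chi_{jkm}$ lies at oscillator level $l-2j-k$.

All cross terms in $\int|f|^2|y|^{-2}$ vanish, because either the angular factors or the factors $\chi$ are orthogonal. Moreover,

$$\int|\varphi_{jkm}|^2|y|^{-2}\,dy=\frac1{k+1/2}\le2 .$$

This is the Laguerre identity $\int_0^\infty t^{\alpha-1}e^{-t}(L_j^\alpha)^2\,dt=\alpha^{-1}\int_0^\infty t^{\alpha}e^{-t}(L_j^\alpha)^2\,dt$ with $\alpha=k+\frac12$. Hence $\int|f|^2|y|^{-2}\le2\int|f|^2$. Evaluating the radial integrals gives $\int_S|Y|^2|y|^{-2}\le2(l+\mu)\int_S|Y|^2$. ∎

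**Step 1: monodromy.** In $\mathcal H=L^2(S)\oplus L^2(S)$, put $\mathbf u=(u,\Lambda^{-1}(u'+\mu u))$. Equation (4) says that, weakly,

$$\mathbf u'=\big(A+B(e^s)\big)\mathbf u,\qquad A=\begin{pmatrix}-\mu&\Lambda\\ \Lambda&-\mu\end{pmatrix},\qquad B(r)=rB_1+r^2B_2 .$$

The operators $B_1(f,g)=(0,\Lambda^{-1}Wf)$ and $B_2(f,g)=(0,-E\Lambda^{-1}f)$ are bounded.

The operator $A$ is self-adjoint. If $Y$ has degree $l$, then $(Y,Y)$ and $(Y,-Y)$ are eigenvectors with eigenvalues $l$ and $-l-(n-2)$. These are integers, so $e^{2\pi\mathrm iA}=I$. The spectral projections $\Pi_\lambda$ have finite rank. By Lemma 6 and duality,

$$\|\Pi_\lambda B_j\|\le C(1+|\lambda|)^{-1/2},\qquad j=1,2.\tag{6}$$

For $r\in\mathbb C$, define the propagator $P_r(\theta)$ by

$$P_r(\theta)=e^{\mathrm i\theta A}+\mathrm i\int_0^\theta e^{\mathrm i(\theta-t)A}B(re^{\mathrm it})P_r(t)\,dt,\tag{7}$$

with strong integrals. Its Dyson series converges in norm and is entire in $r$. Uniqueness for this Volterra equation gives

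$$P_r(\theta+\theta')=P_{re^{\mathrm i\theta}}(\theta')P_r(\theta),\qquad \mathbf u(s+\mathrm i\theta)=P_{e^s}(\theta)\mathbf u(s).$$

In particular $P_r(\theta)$ is invertible. The monodromy operator $\mathcal M(r)=P_r(2\pi)$ satisfies $\mathcal M(0)=I$ and

$$\mathbf u(s+2\pi\mathrm i)=\mathcal M(e^s)\mathbf u(s),\qquad \mathcal M(re^{\mathrm i\theta})=P_r(\theta)\mathcal M(r)P_r(\theta)^{-1}.\tag{8}$$

**Step 2: $\mathcal M(r)-I$ is compact.** Fix $r$ and $f\in\mathcal H$. Let $f_k$ be the Fourier coefficients of $t\mapsto P_r(t)f$ on $[0,2\pi]$. By (7),

$$\Pi_\lambda(\mathcal M(r)-I)f=2\pi\mathrm i\,\Pi_\lambda\big(rB_1f_{\lambda-1}+r^2B_2f_{\lambda-2}\big).$$

Bessel's inequality and (6) give

$$\sum_{|\lambda|>K}\|\Pi_\lambda(\mathcal M(r)-I)f\|^2\le C_rK^{-1}\|f\|^2 .$$

So $\mathcal M(r)-I$ is a norm limit of finite-rank operators.

**Step 3: the spectrum of $\mathcal M(r)$ is $\{1\}$.** Fix $\zeta\ne1$. The operator $\mathcal M(0)-\zeta$ is invertible. By Step 2 and the analytic Fredholm theorem, the set of $r$ for which $\mathcal M(r)-\zeta$ is not invertible is discrete. By (8) this set is invariant under rotations, and it does not contain $0$. It is therefore empty.

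Consequently $\log\mathcal M(r)$, defined by the Riesz integral over $|\zeta-1|=1/2$, is entire in $r$.

**Step 4: $\mathcal M'(0)=0$.** By (7),

$$\mathcal M'(0)=2\pi\mathrm i\sum_\lambda\Pi_{\lambda+1}B_1\Pi_\lambda .$$

Since $n-2\ge4$, two consecutive integers in the spectrum of $A$ belong to harmonic degrees of opposite parity. As $W$ is even, every term vanishes. Thus

$$\log\mathcal M(r)=2\pi\mathrm i\,r^2\mathcal L(r),\qquad\text{with }\mathcal L\text{ entire}.$$

**Step 5: the expansion.** By (8), the entire function $\exp(-se^{2s}\mathcal L(e^s))\,\mathbf u(s)$ has period $2\pi\mathrm i$. It is bounded as $\operatorname{Re}s\to-\infty$ with $|\operatorname{Im}s|\le\pi$. By the removable singularity theorem, it equals $\mathbf g(e^s)$ with $\mathbf g$ entire.

Let $\Phi(r,w)$ be the first component of $e^{w\mathcal L(r)}\mathbf g(r)$. Then $\Phi:\mathbb C^2\to L^2(S)$ is entire, and

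$$\psi(R\,\cdot)=\Phi(R,\,R^2\log R).$$

Writing $\Phi=\sum\phi_{ij}r^iw^j$ and $\psi_{kj}=\phi_{k-2j,\,j}$, we obtain (1) with convergence in $L^2(S)$.

**Step 6: Lipschitz bounds.** Let $\mathcal D=r\partial_r+(2w+r^2)\partial_w$. The entire $H^{-2}(S)$-valued function

$$\big((\mathcal D+\mu)^2-\Lambda^2-rW+r^2E\big)\Phi$$

vanishes on the curve $(R,R^2\log R)$. The monomials $R^{i+2j}(\log R)^j$ have distinct orders as $R\to0$, so the dominant nonzero Taylor term could not be cancelled. The function therefore vanishes identically.

It follows that for every $(r,w)\in\mathbb C^2$, the function

$$v(y)=\Phi\big(r|y|,\ |y|^2(w+r^2\log|y|)\big)(y/|y|)$$

solves $\Delta v=(rV-r^2E)v$ on $1/2<|y|<2$. By (B), $\|\Phi(r,w)\|_{W^{1,\infty}(S)}$ is bounded on compact subsets of $\mathbb C^2$. Cauchy's formula gives $\|\phi_{ij}\|_{W^{1,\infty}}\le C_\rho\,\rho^{-i-j}$ for every $\rho>1$. Since $i+j\ge k/2$ when $k=i+2j$, Theorem 2 follows. ∎

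## 5. Proof of Theorem 1

The dimension bound follows by counting. Suppose $g$ is $C^1$ where all $r_j>0$, with $|g|\le\delta$ and $|\nabla g|\le\delta\sum r_j^{-1}$. Since $1/r\in L^2_{\rm loc}(\mathbb R^3)$ and the planes $r_j=0$ have codimension three, $e^{-\sum r_j}g$ belongs to $H^1$ and

$$\|e^{-\sum r_j}g\|_{H^1}\le C\delta.\tag{9}$$

In particular $\mathcal V_p\subset H^1$.

We will cut $\psi$ into $O((\log p)^N)$ pieces and approximate each piece by functions of the form (2).

### 5.1 Sectors

In a frame $T$, every form can be written as $\ell_a=b_a+\sum_jc_{aj}y_j$, with $b_a\in\mathbb R^3$ and scalars $c_{aj}$ not all zero. Let $U_T(\alpha)$ be the set of $x\notin\Sigma$ at which all the ratios

$$r_j/r_i\quad(i<j),\qquad\qquad r_j/|\ell_a|\quad(c_{aj}\ne0)\tag{10}$$

are at most $\alpha$.

The sets $U_T(1)$ cover $\mathbb R^n\setminus\Sigma$. To see this, given $x$, choose a frame minimizing $\sum r_j$ and order it so that $r_1\ge\dots\ge r_N$. If $c_{aj}\ne0$, then replacing $a_j$ by $a$ gives another frame, so $|\ell_a|\ge r_j$.

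**Lemma 7.** Let $x\in U_T(2)$. Then $\psi$ extends holomorphically to the complex neighbourhood $\{|y_j'-y_j|<cr_j\text{ for all }j\}$, with bound $Ce^{Cr_1}$. On this set, each quotient $|\ell_a(x')|/|\ell_a(x)|$ continues holomorphically and stays within $1/2$ of $1$.

*Proof.* By (10), $|\ell_a(x')-\ell_a(x)|\le Cc|\ell_a(x)|$. For small $c$ this gives the second assertion.

At real points of the neighbourhood, every form that depends on $y_j$ therefore has length at least $r_j/4$. So Lemma 5 applies in the $y_j$ directions with $d=r_j/4$.

Take a small real box about $x$, with sides proportional to the $r_j$, and rescale it to $[-1,1]^n$. In each single variable, with the others real, $\psi$ extends to the Bernstein ellipse of parameter 2 with bound $Ce^{Cr_1}$. Its tensor Chebyshev coefficients are thus at most

$$Ce^{Cr_1}2^{-\max k_i}\le Ce^{Cr_1}2^{-(k_1+\dots+k_n)/n}.$$

The Chebyshev series therefore converges, with the required bound, on a fixed complex neighbourhood of the box. ∎

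### 5.2 Cutoffs

Let $m$ be a large power of 2, to be chosen proportional to $p$. All constants below are independent of $m$.

Take a smooth nonincreasing $\eta$, equal to 1 on $(-\infty,1]$ and to 0 on $[2,\infty)$, such that

$$|\eta^{(k)}|\le(Cm)^k\qquad(0\le k\le m).\tag{11}$$

For example, convolve the indicator of $(-\infty,3/2]$ with $m$ copies of a standard mollifier supported in $[-1/(2m),1/(2m)]$.

Let $\tilde\chi_T$ be the product of the values of $\eta$ at the ratios (10). Order the frames arbitrarily and put

$$\chi_T=\tilde\chi_T\prod_{T'<T}(1-\tilde\chi_{T'}).$$

Off $\Sigma$ we have $\sum_T\chi_T=1$, and $\chi_T$ is supported in $U_T(2)$. Using the coordinates of $T$ in each term, define

$$\Theta=\sum_T\chi_T\,\eta(r_1/m)\prod_{j=1}^N\eta(-s_j/m).$$

We claim that

$$\|(1-\Theta)\psi\|_{H^1}\le Ce^{-cm}.\tag{12}$$

We have $0\le\Theta\le1$ and $|\nabla\Theta|\le Cm\sum_a|\ell_a|^{-1}$. The function $1-\Theta$ is supported in $\{|x|\ge cm\}\cup\Omega$, where

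$$\Omega=\{|x|\le cm:\ \min_a|\ell_a|\le Cme^{-m}\},\qquad|\Omega|\le Cm^ne^{-3m}.$$

On $\{|x|\ge cm\}$, use $e^{\gamma|x|}\psi\in H^1$ and Hardy's inequality for this function. On $\Omega$, use the boundedness of $\psi$ and $\nabla\psi$ together with Hölder's inequality:

$$\big\||\ell_a|^{-1}\big\|_{L^2(\Omega)}\le|\Omega|^{1/10}\,\big\||\ell_a|^{-1}\big\|_{L^{5/2}(|x|\le cm)} .$$

The last norm grows only polynomially in $m$. This proves (12).

Next let $h_0$ be a power of 2 with $3\log m\le h_0<6\log m$. For $s\le2h_0$, the function $\eta(-s/m)$ is the telescoping sum of the following $O(\log m)$ functions $\beta$. To each we assign a centre $\xi$ and a width $h$.

- **Unit pieces.** For integers $|k|\le2h_0$, take $\beta(s)=\eta(-s/h_0)\,[\eta(s-k+1)-\eta(s-k+2)]$, with $\xi=k$ and $h=1$.
- **Dyadic pieces.** For $h=2h_0,4h_0,\dots,m$, take $\beta(s)=\eta(-s/h)-\eta(-2s/h)$, with $\xi=-h$. On its support, $s\le-h/2\le-3\log m$.

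Each $\beta$ is supported in $|s-\xi|\le h$. If $m\le p$, then $\xi\pm\mathrm ih\in\mathcal P_p$.

On the support of $\chi_T\,\eta(r_1/m)$, all $s_j$ are at most $\log(2m)\le 2h_0$. Hence $\Theta\psi$ is a sum of $O((\log m)^N)$ functions $e^{-\sum r_j}G$, where

$$G=e^{\sum r_j}\,\psi\,\chi_T\,\eta(r_1/m)\prod_{j=1}^N\beta_j(s_j).\tag{13}$$

Fix one such $G$. Substitute $s_j=\xi_j+h_j\tan(\phi_j/2)$, so that

$$e^{\mathrm i\phi_j}=-\frac{s_j-\xi_j-\mathrm ih_j}{s_j-\xi_j+\mathrm ih_j}.\tag{14}$$

The support of $G$ is compact, avoids $\Sigma$, and lies in $|\phi_j|\le\pi/2$. So $G$ is a smooth function of $(\phi_j,\omega_j)_{j\le N}$ on the compact manifold $\mathcal T=(S^1\times S^2)^N$.

### 5.3 Derivative bounds

Consider the $4N$ vector fields on $\mathcal T$ that generate translation of some $\phi_j$, or rotation of some $\omega_j$ about a coordinate axis.

**Lemma 8.** For each such field $\Xi$, we have $\|\Xi^mG\|_\infty\le(Cm)^m$.

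*Proof.* Call a smooth germ $g$ at $t=0$ *tame* if it agrees to order $m$ with a function that is holomorphic and bounded by $C^m$ on $|t|<c$. The constants must be uniform in $m$, the piece and the base point. We use three facts.

1. A tame germ satisfies $|g^{(m)}(0)|\le(Cm)^m$, by Cauchy's estimate.
2. Sums and products of boundedly many tame germs are tame. Tameness is also preserved by the substitutions $t=\tan((\phi+t')/2)-\tan(\phi/2)$ with $|\phi|\le\pi/2$.
3. If $f$ is real for real $t$, holomorphic on $|t|<c$, and satisfies $|f-f(0)|\le C$, then $\eta\circ f$ is tame. Indeed, by (11), the degree-$m$ Taylor polynomial of $\eta$ at $f(0)$ is at most $e^{Cm|w|}$ in modulus at $f(0)+w$.

By fact 3, $\eta\circ f$ is also tame when $f(0)>0$ and $f/f(0)$ is holomorphic and bounded. For either $f(0)\le2$, or the germ of $\eta\circ f$ vanishes.

Fix $x\in\operatorname{supp}G$. Then $x\in U_T(2)$ and all $r_i\le4m$. By facts 1 and 2, it suffices to show that each factor of (13) is tame along two kinds of curves through $x$. The first kind rotates one $y_j$. The second is the shift $s_j\mapsto s_j+h_jt$, which multiplies $y_j,\dots,y_N$ by $e^{h_jt}$. Along both, the factors $\beta_i$ are tame by fact 3.

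*Rotations, and shifts in a unit piece.* For complex $|t|<c$, the curve stays in the neighbourhood of Lemma 7. There $e^{\sum r_i}\psi$ is holomorphic and bounded by $C^m$. Every length, divided by its initial value, stays within $1/2$ of 1. So all the cutoff factors are tame too.

*Shifts in a dyadic piece.* Here we need Theorem 3. Write $h=h_j$. We have $s_j<0$, $h\le2|s_j|$ and $m\le e^{|s_j|/3}$.

Let $x_0$ be obtained from $x$ by setting $y_j=\dots=y_N=0$. Let $Z$ consist of the directions along which $y_j,\dots,y_N$ are constant. The curve is $x(t)=x_0+e^{ht}(x-x_0)$, and

$$|x-x_0|\le Cr_j\le Cm\,e^{s_j}\min(1,r_{j-1})\le Ce^{2s_j/3}\min(1,r_{j-1}).\tag{15}$$

If $c_{ai}\ne0$ for some $i<j$, then $|\ell_a(x)|\ge r_i/2\ge r_{j-1}/4$. By (15), $|\ell_a(x_0)|\ge r_{j-1}/8$ for large $m$. Every other form equals the constant $b_a$ on $x_0+Z$, and there are only finitely many such constants. So Theorem 3 applies with $d=c\min(1,r_{j-1})$.

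Write $x-x_0=d(e^\sigma\omega+z)$, with $\omega$ a unit vector in $Z^\perp$ and $z\in Z$. Then

$$\psi(x(t))=u(\sigma+ht,\ \omega,\ e^{ht}z).$$

For complex $|t|<1/12$ we have $|ht|\le|s_j|/6$. By (15),

$$|e^{ht}|\,\frac{|x-x_0|}{d}\,\big(1+|\operatorname{Im}ht|\big)\le Ce^{s_j/2}(1+|s_j|).\tag{16}$$

Since $s_j\le-3\log m$, the right side tends to 0 as $m\to\infty$. For large $m$ the arguments of $u$ therefore stay in the region (3). So $\psi(x(t))$ is holomorphic and bounded on $|t|<1/12$.

On this disc, internal lengths are multiplied by $e^{ht}$ and stay much smaller than $d$, by (16). External lengths continue holomorphically with small relative change. Hence $e^{\sum r_i}$ and $\eta(r_1/m)$ are tame.

Finally, $\chi_T$ is a fixed polynomial in values of $\eta$ at ratios of two lengths. There are three cases.

- A ratio of two internal lengths is constant along the curve.
- For a ratio $f$ of two external lengths, $f/f(0)$ is holomorphic and bounded.
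- A mixed ratio is either less than 1 or greater than 2 at $t=0$, so the corresponding germ is constant.

Thus $\chi_T$ is tame as well. ∎

### 5.4 Spectral truncation

We have $\Delta_{\mathcal T}=\sum\Xi^2$. Each $\Xi$ is skew-adjoint and commutes with $\Delta_{\mathcal T}$. The eigenvalues $\lambda$ of $-\Delta_{\mathcal T}$ are integers. Let $G_\lambda$ be the corresponding components of $G$.

Since $\sum_\Xi\|\Xi G_\lambda\|_2^2=\lambda\|G_\lambda\|_2^2$, some $\Xi$ satisfies $\|\Xi G_\lambda\|_2^2\ge\frac{\lambda}{4N}\|G_\lambda\|_2^2$. Jensen's inequality for the spectral measure of this $\Xi$, followed by Lemma 8, gives

$$\Big(\frac\lambda{4N}\Big)^{m/2}\|G_\lambda\|_2\le\|\Xi^mG_\lambda\|_2\le\|\Xi^mG\|_2\le(Cm)^m .$$

Sobolev's inequality gives $\|G_\lambda\|_{C^1}\le C\lambda^{2N}\|G_\lambda\|_2$ for $\lambda\geq1$. Put $\tilde G=\sum_{\lambda\le p^2}G_\lambda$. For $m\ge4N+4$, summing over $\lambda>p^2$ yields

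$$\|G-\tilde G\|_{C^1(\mathcal T)}\le Cp^{4N+2}(C_1m/p)^m ,$$

where $C_1\ge1$ is independent of $m$ and $p$. For large $p$, choose the power of two $m$ so that

$$\frac{p}{2eC_1}<m\le\frac{p}{eC_1}.$$

Then $\|G-\tilde G\|_{C^1(\mathcal T)}\le Ce^{-cp}$.

The function $\tilde G$ is a combination of products $\prod_je^{\mathrm ik_j\phi_j}Y_j(\omega_j)$ with $|k_j|\le p$ and $\deg Y_j\le p$. By (14), $e^{-\sum r_j}\tilde G\in\mathcal V_p$.

Since $|d\phi_j/ds_j|\le2$, the $x$-gradients of $\phi_j$ and $\omega_j$ are bounded by $C\sum r_i^{-1}$. So (9) gives

$$\|e^{-\sum r_j}(G-\tilde G)\|_{H^1}\le Ce^{-cp}.$$

Summing over the $O((\log p)^N)$ pieces and adding (12), we obtain $\operatorname{dist}_{H^1}(\psi,\mathcal V_p)\le Ce^{-cp}$. The bound in terms of $M$ follows from $p\le M\le C(p^3\log p)^N$.

### 5.5 Ritz values

A permutation of the electrons maps frames to frames, up to the signs of the $y_j$. Hence it preserves $\mathcal V_p$. The projection onto a Pauli symmetry class therefore maps $\mathcal V_p$ into itself, and it is a contraction in $H^1$.

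Let $E_k$ be the $k$th eigenvalue in that class, lying below the ionization threshold. Each of the first $k$ orthonormal eigenfunctions is within $Ce^{-cp}$ of the projected space in $H^1$. The quadratic form of $H$ is bounded on $H^1$. By the min–max principle, the $k$th Ritz value satisfies

$$0\le E_k^{(p)}-E_k\le Ce^{-cp}$$

for all large $p$. This completes the proof of Theorem 1. ∎

**Remarks.**

1. Without Theorem 3 only unit pieces would be available, and the same argument would need dimension of order $p^{4N}$. The continuation along spirals reduces this to $(p^3\log p)^N$.
2. For helium S-states, averaging over rotations leaves only the Legendre factors $P_l(\omega_1\cdot\omega_2)$ with $l\le p$. So $O(p^3\log^2p)$ functions give error $O(e^{-cp})$.
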